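\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ran}{ran}

\begin{document}

\title[A noncommutative Ornstein theorem]{A noncommutative Ornstein theorem for every countably infinite group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
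Ornstein's theorem, as extended by Stepin, Ornstein--Weiss, Bowen and Seward, says that over any countably infinite group, Bernoulli shifts with bases of equal entropy are isomorphic. Vaes and Verraedt asked for a noncommutative version, in which the ratio group of the base state is a second invariant. We prove it for every countably infinite group $G$ and all type I factors with faithful normal states of finite entropy: if the eigenvalue lists $p,q$ of the states satisfy
\[
H(p)=H(q)<\infty\quad\text{and}\quad\Gamma(p)=\Gamma(q),
\]
where $\Gamma(p)$ is the group generated by the ratios of the eigenvalues, then the two Bernoulli actions of $G$ are conjugate. No infinite amenable subgroup is needed. The conjugacy comes from an isomorphism of the classical Bernoulli shifts that preserves the homoclinic relation.

As applications, (1) the corresponding Connes--St{\o}rmer actions of $G$ are conjugate; (2) over a sofic group, the pair $(H,\Gamma)$ classifies Bernoulli shifts of finite base entropy up to isomorphisms preserving the homoclinic relation.
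\end{abstract}

\maketitle

\section{Introduction}
\subsection{Motivations and main theorems}

In what follows $G$ is a countably infinite group. An \emph{alphabet} $(A,p)$ is a finite or countable set with strictly positive probability weights, and the weight $p(x)$ of a finite word $x$ is the product of the weights of its letters. The \emph{entropy} and the \emph{ratio group} are
\[
H(p)=-\sum_{a\in A}p(a)\log p(a),\qquad
\Gamma(p)=\langle p(a)/p(a'):a,a'\in A\rangle\le\mathbb R_{>0}.
\]
The group $G$ acts on $(A^G,p^G)$ by $(gx)_h=x_{g^{-1}h}$. Two configurations are \emph{homoclinic}, written $x\sim x'$, if they differ at finitely many coordinates. Let $\varphi_p$ be the state on $B(\ell^2A)$ with diagonal density $p$. Every faithful normal state on a type I factor has this form. The \emph{noncommutative Bernoulli action} is the shift action of $G$ on
\[
\cM_p=\overline{\bigotimes_{g\in G}}\,(B(\ell^2A),\varphi_p).
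\]

Ornstein \cite{O} proved for $G=\Z$ that $H(p)=H(q)$ implies that the classical shifts are isomorphic. Stepin \cite{St} observed that this property passes from a subgroup to the whole group, and Ornstein and Weiss \cite{OW} established it for infinite amenable groups. Groups with no infinite amenable subgroup required different ideas. Bowen \cite{B2} treated all countably infinite groups when both bases have more than two atoms, and Seward \cite{Se} removed that restriction.

Noncommutative entropy was introduced by Connes and St{\o}rmer \cite{CS} and extended to non-tracial states in \cite{CNT}. For $G=\Z$, both $H(p)$ and $\Gamma(p)$ are invariants of the action on $\cM_p$. In the introduction of \cite{VV}, Vaes and Verraedt asked whether these two invariants determine the Bernoulli action for large classes of groups, and recorded that this was open even for $\Z$. Recently Nicoara and Popa \cite{NP} solved the tracial problem: the restrictions of the shifts to the centralizers of the product states are classified by entropy, over $\Z$ and over amenable groups. Their isomorphisms preserve the relation of being homoclinic \emph{with equal weights}. This leaves the following question: \textbf{do entropy and ratio group determine the action on $\cM_p$ for every countably infinite group?}

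We show that they do when the entropy is finite. Write $p\approx_Gq$ if there is a $G$-equivariant measure-preserving Borel bijection $\Theta$, between invariant conull subsets of $(A^G,p^G)$ and $(B^G,q^G)$, such that
\[
x\sim x'\iff\Theta x\sim\Theta x'.
\]

\begin{theorem}\label{thm:main}
Let $G$ be any countably infinite group. If two alphabets $(A,p)$ and $(B,q)$ satisfy $H(p)=H(q)<\infty$ and $\Gamma(p)=\Gamma(q)$, then
\begin{itemize}
\item $p\approx_Gq$;
\item in particular, the Bernoulli actions of $G$ on $\cM_p$ and $\cM_q$ are conjugate by a state-preserving isomorphism that carries $L^\infty(A^G)$ onto $L^\infty(B^G)$.
\end{itemize}
\end{theorem}

\begin{remark}
The vectors $(\frac12,\frac14,\frac1{16},\frac1{16},\frac1{16},\frac1{16})$ and $(\frac12,\frac14,\frac18,\frac1{32},\frac1{32},\frac1{32},\frac1{32})$ both have entropy $2\log2$ and ratio group $2^{\Z}$. So over every $G$, a shift built from $6\times6$ matrices is conjugate to one built from $7\times7$ matrices.
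\end{remark}

\begin{remark}
Equality of the ratio groups is necessary, because $\Gamma(p)$ is the point spectrum of the modular operator of the product state. The problem in \cite{VV} also covers infinite entropy and amenable bases that are not of type I, and it asks when entropy is an invariant. Those parts are not treated here.
\end{remark}

We follow the scheme of Bowen \cite{B2}. A common factor of the two shifts is used to cut $G$ into random lines, and a relative isomorphism theorem is applied along each line. As in Seward \cite{Se}, a finite subgroup supplies enough common factors. The new difficulty is that changing one coordinate may change the common factor, and hence the lines themselves. Two results overcome it. Theorem \ref{thm:lines} constructs lines that change only by a finitely supported permutation. Theorem \ref{thm:rel} takes the place of Thouvenot's relative theorem \cite{T}, and it respects all finite changes, including those that alter the common factor.

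Several ingredients adapt earlier ideas. Markers and intermediate alphabets go back to Keane and Smorodinsky \cite{KS}. Improving a joining alternately in the two directions is the method of Burton and Rothstein, see \cite{BKS}. Our matching of towers is in the spirit of Dye \cite{D}, and the repeated use of one reservoir is similar to catalysis in quantum thermodynamics \cite{A}.

\subsection{Applications}
\subsubsection{Connes--St{\o}rmer actions}
The \emph{Connes--St{\o}rmer action} is the restriction of the Bernoulli action to the centralizer of the product state. A state-preserving isomorphism preserves centralizers, so we obtain the following.

\begin{corollary}
Under the hypotheses of Theorem \ref{thm:main}, the Connes--St{\o}rmer actions of $G$ defined by $p$ and $q$ are conjugate.
\end{corollary}

For amenable groups this is contained in \cite{NP}, where the ratio group plays no role. For nonamenable groups, conjugacy of the Connes--St{\o}rmer actions implies conjugacy of the full actions \cite[Theorem 1.2]{R}, so the hypothesis on $\Gamma$ cannot be dropped.

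\subsubsection{Sofic groups}
Over a sofic group, finite base entropy is an isomorphism invariant \cite{B1}. Also, $\Gamma(p)$ is the set of values taken with positive measure by the Radon--Nikodym cocycle of the homoclinic relation. Hence Theorem \ref{thm:main} gives a complete classification.

\begin{corollary}
Let $G$ be sofic and $H(p),H(q)<\infty$. Then $p\approx_Gq$ if and only if $H(p)=H(q)$ and $\Gamma(p)=\Gamma(q)$.
\end{corollary}

Section \ref{sec:pre} introduces the random block codes on which the proof is based. Section \ref{sec:rel} proves the relative theorem over $\Z$, and Section \ref{sec:lines} constructs the lines. Theorem \ref{thm:main} is deduced in Section \ref{sec:main}.

\section{Preliminary}\label{sec:pre}
\subsection{Codes}
A \emph{labelled set} is a countable set with positive summable weights and a map to a finite set of labels. Two labelled sets $(\mathcal A,p)$ and $(\mathcal B,q)$ are \emph{compatible} if each label has the same total weight in both. In a product of labelled sets, weights are multiplied and labels are listed.

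\begin{definition}[Pieces and codes]
A \emph{piece} is a label-preserving bijection $\beta$ from a nonempty finite subset of $\mathcal A$ onto a subset of $\mathcal B$, such that $q(\beta x)=\rho_\beta\,p(x)$ for a constant $\rho_\beta$. A \emph{code} is a pair $(\cP,\cQ)$ of random families of pieces such that the domains of the members of $\cP$ partition $\mathcal A$, the ranges of the members of $\cQ$ partition $\mathcal B$, and
\begin{equation}\label{eq:balance}
\PP(\beta\in\cP)=\rho_\beta\,\PP(\beta\in\cQ)\quad\text{for every piece }\beta.
\end{equation}
In a \emph{partial code} these domains, and these ranges, are only required to be disjoint. A code between $A^n$ and $B^n$ is said to have \emph{length} $n$.
\end{definition}

Inverting all pieces exchanges the roles of $\mathcal A$ and $\mathcal B$. The following operations preserve \eqref{eq:balance}, and so produce codes from codes:
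\begin{itemize}
\item taking the product of independent codes;
\item precomposing with a permutation of $\mathcal A$ that preserves weights and labels;
\item partitioning the set of labels and using a separate code over each part;
\item cutting every piece along a fixed partition of $\mathcal B$.
\end{itemize}

\begin{lemma}\label{lem:complete}
Every partial code between compatible sets can be completed to a code by adding one-point pieces.
\end{lemma}
\begin{proof}
Put $u(x)=p(x)\PP(x\text{ is uncovered})$ and $u'(y)=q(y)\PP(y\text{ is uncovered})$. By \eqref{eq:balance}, $u$ and $u'$ have the same sum $U_l$ over each label $l$. In $\cP$, send each uncovered $x$ of label $l$ to a random $y$ of that label, chosen with probability $u'(y)/U_l$. Treat $\cQ$ symmetrically. For the piece $\beta:x\mapsto y$, both $p(x)\PP(\beta\in\cP)$ and $q(y)\PP(\beta\in\cQ)$ increase by $u(x)u'(y)/U_l$.
\end{proof}

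The completion of the empty partial code is called the \emph{trivial code}. For a labelled alphabet $(A,p)$, let $A_l$ be the set of letters with label $l$, and let $p_l$ be the normalized restriction of $p$ to it. A \emph{layout} assigns to each $x\in A^n$ a family $\cI(x)$ of disjoint intervals of sites, in such a way that $\cI(x)$ is unchanged when $x$ is modified inside these intervals.

\begin{lemma}\label{lem:glue}
Let $A,B$ be compatible alphabets, $C$ a code of length $T$, and $\cI$ a layout on $A^n$ with intervals of length $T$. There is a code of length $n$ in which the piece containing $x$ is the product of the pieces of independent copies of $C$ containing the words $x|_I$, $I\in\cI(x)$, and of a one-point piece on the remaining sites.
\end{lemma}
\begin{proof}
The layout partitions $A^n$ into subcubes, each specified by a family of intervals and a word $x^\circ$ on the remaining sites. For each subcube, draw a word $y^\circ$ from $q$ conditioned on the labels $z^\circ$ of $x^\circ$. Use copies of $\cP$ on the intervals and $x^\circ\mapsto y^\circ$ elsewhere. This defines the first family.

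For the second, draw independent letters $\xi_{i,l}$ with law $p_l$, for all sites $i$ and labels $l$. If $y\in B^n$ has labels $z$, put $\xi(y)=(\xi_{i,z_i})_i$. Then $y\mapsto\cI(\xi(y))$ is a layout on $B^n$. On each of its subcubes use copies of $\cQ$ on the intervals and $\xi(y)^\circ\mapsto y^\circ$ elsewhere.

A piece with components $\beta_1,\dots,\beta_k$ and $x^\circ\mapsto y^\circ$ occurs in the two families with probabilities
\[
q(y^\circ\mid z^\circ)\prod_j\PP(\beta_j\in\cP)\quad\text{and}\quad
p(x^\circ\mid z^\circ)\prod_j\PP(\beta_j\in\cQ).
\]
By compatibility, the first equals the second times $\frac{q(y^\circ)}{p(x^\circ)}\prod_j\rho_{\beta_j}$. This is \eqref{eq:balance}.
\end{proof}

\subsection{Mass transport}
Let $K\le G$ be finite, $V=G/K$ and $o=K\in V$. For a random function $f:V\times V\to[0,\infty]$ with $G$-invariant law, the mass transport principle states that $\EE\sum_vf(o,v)=\EE\sum_vf(v,o)$. We use three standard consequences, for random objects with jointly invariant law.
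\begin{itemize}
\item[(M1)] A random subset of $V$ that is almost surely finite is almost surely empty.
\item[(M2)] If $\tau$ is a random partial injection and $W\subset\dom\tau$, then $\PP(o\in W)=\PP(o\in\tau W)$.
\item[(M3)] Every orbit of a random partial injection is almost surely a finite path, a cycle or a two-sided infinite path.
\end{itemize}
For (M3), let each point of a one-sided infinite orbit send unit mass to its endpoint.

\section{Relative isomorphism theorem}\label{sec:rel}
In this section $(A,p)$ and $(B,q)$ are compatible alphabets of finite entropy. Their label set $\cL$ has a distinguished element $*$, and a site with this label is called a \emph{star}. Let $\nu$ be a shift-invariant probability measure on $\cL^{\Z}$, and put
\[
\mu_A=\int\bigotimes_{i\in\Z}p_{z_i}\,d\nu(z),\qquad
\mu_B=\int\bigotimes_{i\in\Z}q_{z_i}\,d\nu(z).
\]
We make two assumptions.
\begin{itemize}
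\item[(H1)] $\Gamma(p)=\Gamma(p_*)=\Gamma(q)=\Gamma(q_*)=\Gamma\ne\{1\}$.
\item[(H2)] There are constants $\nu_*>0$ and $h$ such that, for $\nu$-almost every $z$, the stars have frequency $\nu_*$ and both $\frac1n\sum_{i=1}^nH(p_{z_i})$ and $\frac1n\sum_{i=1}^nH(q_{z_i})$ tend to $h$.
\end{itemize}

\begin{theorem}\label{thm:rel}
There is a shift-equivariant measure-preserving Borel bijection $\Theta$, between invariant conull subsets of $(A^{\Z},\mu_A)$ and $(B^{\Z},\mu_B)$, which preserves the label at every site and satisfies $x\sim x'\iff\Theta x\sim\Theta x'$.
\end{theorem}

Note that $x$ and $x'$ are allowed to have different labels.

\subsection{Some lemmas}
Write $E$ for the alphabet $(A_*,p_*)$. Words in $E$ will serve as reservoirs. Let $\theta_\ell$ be the law of the weight $p_*(e)$ of a random word $e\in E^\ell$. Convolutions are taken in $\mathbb R_{>0}$, and $\|\cdot\|$ is the $\ell^1$ norm.

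\begin{lemma}\label{lem:smooth}
If $a,b$ are finite positive measures on the same coset of $\Gamma$, then
\[
\lim_{\ell\to\infty}\|a*\theta_\ell-b*\theta_\ell\|=\bigl|\|a\|-\|b\|\bigr|.
\]
\end{lemma}
\begin{proof}
By dominated convergence and (H1), it suffices to show that $\|\delta_\gamma*\theta_\ell-\theta_\ell\|\to0$ when $\gamma$ is the ratio of the weights of two letters of $E$. Condition on the set of sites carrying one of these two letters, and on the letters elsewhere. The weight is then a constant times $\gamma^X$, where $X$ is binomial and its number of trials tends to infinity in probability. The $\ell^1$ distance between the laws of $X$ and $X+1$ is twice the largest atom, which tends to zero.
\end{proof}

The \emph{charge} of $y\in B^L$ is $\chi(y)=(q(y),\mathbf n(y))$, where $\mathbf n(y)$ counts the occurrences of each label. It lies in the group $\mathbb R_{>0}\times\Z^{\cL}$, which we write multiplicatively. A \emph{copy} of a set $w\subset B^L$ is a label-preserving injection $\iota:w\to A^L\times E^\ell$ that multiplies all weights by a constant $\kappa_\iota$.

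\begin{lemma}\label{lem:copies}
Let $0<\eta<1/10$ and let $F\subset\Gamma\times\Z^{\cL}$ be finite. For all large $L$ the following holds with $\ell=\lceil\eta L\rceil$. Suppose that $B^L$ is partitioned into sets, called \emph{windows}, such that $\chi(y)\chi(y')^{-1}\in F$ whenever $y,y'$ lie in the same window. Then there are a collection of windows, called \emph{regular}, of total $\mu_B$-measure greater than $1-\eta$, and a family of copies of them with disjoint images, such that
\[
1-3\eta\le\sum_{\iota\text{ a copy of }w}\kappa_\iota\le1\quad\text{for every regular }w.
\]
\end{lemma}
\begin{proof}
Windows are finite, since the weights in a window are bounded below. Put $\delta=\eta H(p_*)/4>0$. Call $w$ regular if it contains a word $y_w$ whose labels $z$ satisfy
\[
q(y_w\mid z)\ge e^{-L(h+\delta)},\qquad\sum_iH(p_{z_i})\ge L(h-\delta).
\]
By (H2) and the law of large numbers, such words have measure tending to $1$.

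For a label word $z$, let $P(z)$ be its total weight. Let $N_z(s)$ be the number of pairs $(x,e)\in A^L\times E^\ell$ with labels $z$ and weight $s$. The conditional law of the weight, given $z$, is
\[
m_z(s)=sN_z(s)/P(z).
\]
For regular $w$ write $m_w=m_{z(y_w)}$ and $t_w=q(y_w)$, and put $f_y=q(y)/t_w$ for $y\in w$. Call $s$ \emph{good} for $w$ if
\begin{equation}\label{eq:good}
m_w(s)t_w/s\ge1/\eta\quad\text{and}\quad m_{z(y)}(f_ys)\ge(1-\eta)m_w(s)\ \text{ for all }y\in w.
\end{equation}
We claim that the good values have $m_w$-measure tending to $1$, uniformly in $w$.

Let $z=z(y_w)$. Then $m_w(s)t_w/s=N_z(s)q(y_w\mid z)$. The number $N_z(s)$ is at least the number of distinct pairs obtained from any one pair of weight $s$ by permuting letters among sites with equal labels. By the law of large numbers and Stirling's formula, applied after merging all but finitely many letters, this is at least $e^{L(h-2\delta)+\ell H(p_*)}$ with probability tending to $1$. In that case $m_w(s)t_w/s\ge e^{\delta L}$. This settles the first condition.

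The second condition depends on $y$ only through its charge, so it consists of at most $|F|$ inequalities. After reordering sites, $z(y)$ and $z$ differ at boundedly many places. Hence $m_{z(y)}(f_y\,\cdot)$ and $m_w$ have the forms $a*c*\theta_\ell$ and $b*c*\theta_\ell$. Here $c$ is a probability measure, and $(a,b)$ belongs to a fixed finite list of pairs of probability measures on a common coset of $\Gamma$. By Lemma \ref{lem:smooth} their distance tends to zero uniformly. Each inequality fails on a set of $m_w$-measure at most $1/\eta$ times that distance. This proves the claim.

For each regular $w$ and good $s$ we ask for
\[
n(w,s)=\lfloor(1-\eta)m_w(s)t_w/s\rfloor
\]
copies of $w$ with $\kappa_\iota=s/t_w$. Such a copy sends $y$ to a pair of weight $f_ys$. By \eqref{eq:good}, the number of pairs with labels $z$ and weight $r$ that are required is at most
\[
\sum_{y:\,z(y)=z}m_z(r)\frac{q(y)}r=N_z(r).
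\]
So all the copies can be chosen with disjoint images. Finally, $n(w,s)s/t_w$ lies between $(1-2\eta)m_w(s)$ and $m_w(s)$. Summing over good $s$ finishes the proof.
\end{proof}

A \emph{random $n$-block} is a pair $(J,x)$, where $J$ is uniform among the intervals of length $n$ containing $0$, and $x$ is the restriction to $J$ of an independent point with law $\mu_A$. We identify $J$ with $[0,n)$ when applying a code or a layout.

\begin{lemma}\label{lem:layout}
Given $T\ge1$ and $\eta>0$, there is $R$ such that for all large $n$ there is a layout $\cI$ on $A^n$, with intervals of length $T$, having the following properties for a random $n$-block $(J,x)$.
\begin{enumerate}
\item With probability $1-O(\eta)$, we have $[-R,R]\subset J$, and $0$ lies in an interval $J_0\in\cI(x)$ given by a fixed function of $x|_{[-R,R]}$.
\item The law of $(J_0,x|_{J_0})$ is within $O(\eta)$ in total variation of that of a random $T$-block.
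\end{enumerate}
\end{lemma}
\begin{proof}
Fix $a_1\in A_*$. By (H1), $0<p_*(a_1)<1$. Choose $j$ so that a binomial variable with parameters $j$ and $p_*(a_1)$ is within $\eta$ of uniform modulo $T$. Choose $D>T$ so that $[-D,-T)$ contains at least $j$ stars with probability greater than $1-\eta$. Take $T_1>D/\eta$, and then a large even $m$.

We define the layout for a word on any interval, including $\Z$. A site $i$ is a \emph{marker} if the $m$ sites ending at $i$ belong to the interval and none of them carries $a_1$. After each marker, the first star is a \emph{post}, the next $T_1$ sites form a \emph{cell}, the first star after that cell is a post, and so on. We keep the posts and cells that end before the next marker and inside the interval. A cell is \emph{protected} if it lies between two posts of the same marker which carry $a_1$ and are at distance at most $m$.

Any $m$ consecutive sites meeting a protected cell contain one of these two posts. Therefore a change inside a protected cell, even a change of labels, leaves the markers unchanged. It then leaves the posts, their letters and the protected cells unchanged.

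In each protected cell with at least $j$ stars, let $c$ be the number of letters $a_1$ at its first $j$ stars. Put into $\cI$ all subintervals of length $T$ that lie to the right of these $j$ stars and start at distance congruent to $c$ modulo $T$ from the left end of the cell. This is a layout.

Now let $x\in A^{\Z}$ have law $\mu_A$. A marker in $[-m,m]$ forces one of a bounded number of fixed intervals of length $m/2$ to avoid $a_1$. By (H2) this has probability tending to $0$ as $m\to\infty$. Markers occur almost surely arbitrarily far to the left. Condition on all labels and on the letters to the left of $-m$, and generate posts from the last marker before $-m$, ignoring later markers. Among any $T_1+1$ consecutive stars after that marker, one is a post. So, with probability tending to $1$, each of $[-m/2,0)$ and $(0,m/2]$ contains a post carrying $a_1$.

On these events, a cell containing $0$ is protected. Moreover, if $0$ lies in no cell and $[-D,0)$ contains a star, then some cell ends in $[-D,0)$. By stationarity, the probability that some cell has an endpoint in $[-D,D]$ is at most $2(2D+1)/T_1$. Thus for large $m$, with probability $1-O(\eta)$, a protected cell $J_1$ contains $[-D,D]$ and has its first $j$ stars to the left of $-T$.

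Given the labels and $J_1$, the letters in $J_1$ are independent with laws $p_{z_i}$, because changing them does not affect $J_1$. Hence $J_0$ is within $\eta$ of uniform, and its letters have the correct conditional law. This proves (2) on $\Z$. On the same events $J_0$ is determined by the sites from $m$ before the relevant marker up to $m$. These sites lie in $[-R,R]$ with probability greater than $1-\eta$ if $R$ is large. Taking $n$ much larger than $R$ gives both statements.
\end{proof}

\subsection{Refinement of codes}
A \emph{sample} of a code of length $n$ is a triple $(J,x,\beta)$, where $(J,x)$ is a random $n$-block and $\beta$ is the member of an independent $\cP$ with $x\in\dom\beta$. Its \emph{output} is $y=\beta x$. Given $J$, the pair $(x,\beta)$ has probability
\[
\frac{\nu(z)}{P(z)}\,p(x)\PP(\beta\in\cP)=\frac{\nu(z)}{P(z)}\,q(y)\PP(\beta\in\cQ),
\]
where $z$ is the label word and $P(z)$ its total weight. Hence $(J,y,\beta^{-1})$ is a sample of the inverse code. In particular $y$ is distributed according to $\mu_B$.

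Write $x[a]$ for $x$ overwritten by the word $a$ on the sites of $a$. We say that $(J',x',\beta')$ \emph{extends} $(J,x,\beta)$ if $J\subset J'$, $x'|_J=x$, and
\[
x'[a]\in\dom\beta',\qquad\beta'(x'[a])=(\beta'x')[\beta a]\qquad\text{for all }a\in\dom\beta.
\]
This relation is transitive, and it is unchanged when the codes are inverted. A code $C'$ \emph{$\varepsilon$-refines} $C$ if their samples can be coupled so that the sample of $C'$ extends that of $C$ with probability at least $1-\varepsilon$. Errors add under successive refinements.

\begin{proposition}\label{prop:refine}
Let $C$ be a code of length $n$, let $\varepsilon>0$, and let $b\in B^I$ for a finite interval $I$. There are $R$, a function $\phi$, and arbitrarily long codes that $\varepsilon$-refine $C$ and whose samples satisfy, with probability at least $1-\varepsilon$:
\begin{enumerate}
\item $I\subset J$ and $y[b]\in\ran\beta$;
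\item $[-R,R]\subset J$ and $y_0=\phi(x|_{[-R,R]})$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\eta$ be small. Constants in $O(\eta)$ depend only on $\nu_*$.

\textbf{Step 1: windows.} Pieces are finite, so there is a finite set $\Sigma\subset\Gamma\times\Z^{\cL}$ with the following two properties. With probability greater than $1-\eta$, a sample of $C$ has $\chi(y')\chi(y)^{-1}\in\Sigma$ for all $y'\in\ran\beta$. With $\mu_B$-probability greater than $1-\eta$, we have $\chi(b)\chi(y|_I)^{-1}\in\Sigma$.

The group generated by $\Sigma$ is isomorphic to some $\Z^d$. Tile each of its cosets periodically by translates of a large cube, and translate the tiling at random. Then any given charge $\chi$ lies in the same tile as all of $\chi\Sigma$ with probability greater than $1-\eta$. Let $F$ be the set of quotients of elements of the cube, and take a large multiple $L$ of $n$. Fix a tiling for which the preceding property holds for $\chi(y)$, $y\in B^L$, with $\mu_B$-probability greater than $1-\eta$. The tiles define windows in $B^L$, to which we apply Lemma \ref{lem:copies}.

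Let $C_1=(\cP,\cQ)$ be the product of $L/n$ copies of $C$, cut along the windows. Then $C_1$ $O(\eta)$-refines $C$. Also, in its sample, $y[b]$ is defined and lies in the window of $y$ with probability $1-O(\eta)$.

The copies give a second code $C_{\rm read}$, between $A^L\times E^\ell$ and $B^L\times(B_*,q_*)^\ell$. Its pieces are the maps $\iota(y)\mapsto(y,e')$, $y\in w$, where $\iota$ is a copy of $w$ and $e'\in B_*^\ell$. For the first family, choose $e'$ with probability $q_*(e')$ for each $\iota$. For the second, choose $\iota$ with probability $\kappa_\iota$ for each pair $(w,e')$, and choose nothing with the remaining probability. Such a piece has $\rho=q_*(e')/\kappa_\iota$, so \eqref{eq:balance} holds. We complete this partial code by Lemma \ref{lem:complete}.

\textbf{Step 2: a permutation that makes $C_{\rm read}$ imitate $C_1$.} Choose a finite set $\mathcal F$ of pieces of $C_1$, with ranges in regular windows, which contains the sampled piece with probability greater than $1-2\eta$. Put $\omega_\beta=\PP(\beta\in\cQ)$.

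We introduce a second reservoir $r=(r',r'')\in E^{\ell'}$. The random families $\cP\cap\mathcal F$ and $\cQ\cap\mathcal F$ take finitely many values. If $r'$ is long enough, they can be simulated by functions $\cP(r')$ and $\cQ(r')$, so that each nonempty value has between $1-\eta$ and $1$ times its true probability. The remaining probability goes to the empty family.

Let $W=A^L\times E^\ell\times E^{\ell'}$. For $\beta\in\mathcal F$ consider two kinds of injections of $\ran\beta$ into $W$:
\begin{align*}
y&\mapsto(\beta^{-1}y,e,r)&&\text{where }\beta\in\cP(r'),\ e\in E^\ell,\\
y&\mapsto(\iota y,r)&&\text{where }\beta\in\cQ(r'),\ \iota\text{ is a copy of the window of }\ran\beta.
\end{align*}
Injections of the same kind have disjoint images, also for different $\beta$. Each injection preserves labels and multiplies weights by a constant, its \emph{scale}. The scales are $p_*(e)p_*(r)/\rho_\beta$ and $\kappa_\iota p_*(r)$ respectively. For fixed $\beta$ they lie in one coset of $\Gamma$, because all weights in $W$ do.

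Let $a_\beta(s)$ and $b_\beta(s)$ be $s$ times the number of injections of scale $s$ of the first and second kind. By \eqref{eq:balance} and Lemma \ref{lem:copies},
\[
(1-\eta)\omega_\beta\le\|a_\beta\|\le\omega_\beta,\qquad(1-4\eta)\omega_\beta\le\|b_\beta\|.
\]
Each of $a_\beta,b_\beta$ is the convolution of a measure not depending on $r''$ with the law of $p_*(r'')$. By Lemma \ref{lem:smooth}, if $r''$ is long enough, then
\[
\sum_s\min\{a_\beta(s),b_\beta(s)\}\ge(1-5\eta)\omega_\beta\quad\text{for all }\beta\in\mathcal F.
\]
For each $\beta$ and $s$, pair as many injections of the two kinds as possible. The pairs define a partial injection of $W$ that preserves weights and labels. It extends to a permutation $u$ of $W$ with the same property, since only finitely many points have any given weight.

Say that $(e,r)$ \emph{activates} $\beta$ if the corresponding injection of the first kind exists and is paired. In that case there are a copy $\iota$ and a word $\tilde r$ such that
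\begin{equation}\label{eq:u}
u(x,e,r)=(\iota\beta x,\tilde r)\quad\text{for all }x\in\dom\beta.
\end{equation}
For random $(e,r)$ and $\beta\in\mathcal F$, we have
\begin{equation}\label{eq:active}
(1-5\eta)\PP(\beta\in\cP)\le\PP\bigl((e,r)\text{ activates }\beta\bigr)\le\PP(\beta\in\cP).
\end{equation}

\textbf{Step 3: concatenation.} We have no bound on $\ell'$, so we share this reservoir among many blocks. On $(A^L\times E^\ell)^k\times E^{\ell'}$, apply $u$ to the first factor and the last, then to the second factor and the last, and so on. Call the resulting permutation $U$. Follow $U$ by the product of $k$ copies of $C_{\rm read}$ and the trivial code on the last factor.

Given the labels, each application of $u$ preserves the product measure. Hence the word $r_i$ entering the $i$-th application has law $p_*^{\ell'}$ and is independent of the $i$-th factor $(x_i,e_i)$. Suppose that $(e_i,r_i)$ activates a piece $\beta$ with $x_i\in\dom\beta$. Replacing $x_i$ by $a\in\dom\beta$ does not affect earlier applications. By \eqref{eq:u} it does not affect later ones either. It only changes the $i$-th factor of the image from $\iota\beta x_i$ to $\iota\beta a$. Therefore:
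\begin{itemize}
\item the piece of the new code extends $\beta$;
\item its range contains every word obtained by changing the $i$-th output block within its window;
\item the $i$-th output block is a deterministic function of the input, since the copies have disjoint images.
\end{itemize}

We realize this as a code $C_2$ of length $T=kL+T_0$, where $T_0=\lceil2(k\ell+\ell')/\nu_*\rceil$. For each label word on the last $T_0$ sites with at least $k\ell+\ell'$ stars, use its first $k\ell+\ell'$ stars as the reservoirs, and the trivial code on its other sites. For all other label words use the trivial code throughout.

For large $k$, we have $T_0/T=O(\eta)$, and by (H2) there are enough stars with probability greater than $1-\eta$. By stationarity of $\nu$, given that the origin falls in the $i$-th block of length $L$, that block is a random $L$-block. So \eqref{eq:active} shows that $C_2$ $O(\eta)$-refines $C_1$. With probability $1-O(\eta)$ its sample satisfies (1), and $y_0$ equals a fixed function of $(J,x)$.

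\textbf{Step 4: removing the dependence on $J$.} Apply Lemma \ref{lem:glue} to $C_2$ and the layout of Lemma \ref{lem:layout}. By part (2) of that lemma, the resulting code $O(\eta)$-refines $C_2$, and so inherits (1). By part (1), the block of $C_2$ containing the origin is read from $x|_{[-R,R]}$ with probability $1-O(\eta)$. This gives (2).
\end{proof}

\subsection{Proof of Theorem \ref{thm:rel}}
The hypotheses are symmetric in $A$ and $B$. Starting from the trivial code, apply Proposition \ref{prop:refine} alternately in the two directions, using every finite word of either alphabet, on every finite interval, infinitely often. We get codes $C_k$ of lengths $n_k\to\infty$, where $C_{k+1}$ is obtained from $C_k$ with $\varepsilon=2^{-k}$.

\textbf{The isomorphism.} Couple all the samples $(J_k,x_k,\beta_k)$, with outputs $y_k$. By the Borel--Cantelli lemma, almost surely each sample from some point on extends the previous one. The intervals $J_k$ then increase to $\Z$, so $(x_k,y_k)$ converges to a pair $(x,y)$ with equal labels and with marginals $\mu_A,\mu_B$. Its law is shift-invariant, because $\nu$ is stationary and the origin is uniform in $J_k$. By Proposition \ref{prop:refine}(2), the coordinate of $y$ at $0$ is a limit in probability of functions of $x$, and conversely. Hence $y=\Theta x$ for an equivariant label-preserving isomorphism $\Theta$.

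\textbf{The homoclinic relation.} There are countably many finite words $a$. By the Lebesgue decomposition, there is a conull set $X_0\subset A^{\Z}$ on which the law of $x[a]$ is absolutely continuous with respect to $\mu_A$, for every $a$.

Realize the $j$-th sample afresh, by drawing $x$ from $\mu_A$ independently of $J_j$ and $\cP_j$. Let $\Theta_j(x)$ be the image of $x|_{J_j}$ under the member of $\cP_j$ containing it. Approximate $\Theta(x)_i$ by functions of finitely many coordinates, and use the convergence above. This shows that $\Theta_j(x)_i\to\Theta(x)_i$ in probability for each $i$. By absolute continuity, also $\Theta_j(x[a])_i\to\Theta(x[a])_i$ in probability on the event $\{x[a]\in X_0\}$.

Fix $a$ and $\delta>0$. Choose $k$ with $2^{1-k}<\delta$ and $\PP(x_k[a]\in\dom\beta_k)>1-\delta$. By the definition of extension, for every $j\ge k$ the words $\Theta_j(x[a])$ and $\Theta_j(x)$ agree outside $[-n_k,n_k]$ with probability greater than $1-2\delta$. Letting $j\to\infty$ gives
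\[
\mu_A\{x:\ x[a]\in X_0,\ \Theta(x[a])_i\ne\Theta(x)_i\text{ for some }|i|>n_k\}\le2\delta.
\]
Since $\delta$ and $a$ are arbitrary, $x\sim x'$ implies $\Theta x\sim\Theta x'$ for all $x,x'$ in a conull subset of $X_0$. The same argument applies to $\Theta^{-1}$. Intersecting the resulting sets and their translates completes the proof. \qed

\section{Stable lines in an infinite group}\label{sec:lines}
Let $K\le G$ be finite and $V=G/K$. Let $z\subset G$ be a random set which, independently for each coset, misses it with probability $P_*\in(0,1)$, and otherwise contains one uniformly chosen point of it. A coset missed by $z$ is called \emph{empty}. The law of $z$ is quasi-invariant under changes on finitely many cosets. So every conull set contains a conull set invariant under $G$ and under such changes, and we discard null sets in this sense.

\begin{theorem}\label{thm:lines}
One can assign to almost every $z$, measurably and $G$-equivariantly, a permutation $T_z$ of $V$ with infinite orbits and representatives $d_z(v)\in v$, so that:
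\begin{enumerate}
\item if $z\sim z'$, then $d_z$ and $d_{z'}$ differ at finitely many cosets, and $T_{z'}=\sigma T_z\sigma^{-1}$ for a finitely supported permutation $\sigma$;
\item along every orbit of $T_z$, the empty cosets have frequency $P_*$.
\end{enumerate}
\end{theorem}

\subsection{Some lemmas}
For a finite set $F\subset V$ containing $o$, define the set of markers
\[
R_F(z)=\{g\in z:\ gv\text{ is empty for all }v\in F\setminus\{o\}\}.
\]
Let $W\subset V$ be finite. If a change of $z$ on $W$ alters $R_F$, then some $gF$ meets $W$ and has at least $|F|-|W|-1$ empty cosets. Therefore
\begin{equation}\label{eq:influence}
\PP(\text{some change on }W\text{ alters }R_F)\le|W||K||F|P_*^{|F|-|W|-1}.
\end{equation}

A \emph{segment of length $M$} is an ordered $M$-tuple of elements of $G$ in distinct cosets. We also regard it as a tuple of cosets. An equivariant rule is \emph{local} if its value at $o$ depends on a fixed finite set of coordinates.

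\begin{lemma}\label{lem:segments}
For all $F$, $M$ and $\varepsilon>0$, there is a family of segments of length $M$, with pairwise disjoint sets of cosets, which is a local equivariant function of $R_F$ and covers $o$ with probability greater than $1-\varepsilon$.
\end{lemma}
\begin{proof}
Write $R=R_F$. For $h\ne1$ and any $g$, the event $\{g\in R,\ hg\notin R\}$ has probability at least $\frac{1-P_*}{|K|}P_*^{|F|}$. To see this, require that $g\in z$ and that all other cosets in $gF\cup\{hgK\}$ be empty. Infinitely many of these events are independent. So almost surely $hR\ne R$ for all $h\ne1$.

Enumerate the pairs $(S_j,O_j)$, where $S_j$ is a segment of length $M$ and $O_j\subset2^G$ is a cylinder set such that $hO_j\cap O_j=\emptyset$ whenever $h\ne1$ and $hS_j$ shares a coset with $S_j$. At step $j$, add every $gS_j$ such that $g^{-1}R\in O_j$ and the cosets of $gS_j$ are still unused. The segments added at one step are disjoint.

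For a given $S$, only finitely many $h$ make $hS$ share a coset with $S$. Since $R$ has trivial stabilizer, $S$ therefore occurs in a pair $(S,O_j)$ with $R\in O_j$. Thus fewer than $M$ cosets remain unused forever, and by (M1) none does. Stop after sufficiently many steps.
\end{proof}

\begin{lemma}\label{lem:lln}
Let $(f_v(z))_{v\in V}$ be bounded, real and equivariant, and let $\varepsilon>0$. If $M$ and $|F|$ are large, then any family given by Lemma \ref{lem:segments} satisfies
\[
\EE\Bigl[1_{\{o\text{ is covered}\}}\Bigl|\frac1M\sum_{v\in S(o)}f_v-\EE f_o\Bigr|\Bigr]<\varepsilon,
\]
where $S(o)$ is the segment containing $o$.
\end{lemma}
\begin{proof}
By mass transport, an $L^1$ approximation of $f_o$ changes the left side by at most twice its error. So we may assume that $|f|\le1$, that $\EE f_o=0$, and that $f_v$ depends only on a finite set $W_v$, where $W_{gv}=gW_v$. Again by mass transport, the second moment of the average is
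\[
\frac1M\sum_v\EE\bigl[1_{\{v\in S(o)\}}f_of_v\bigr].
\]
The terms with $W_v\cap W_o\ne\emptyset$ contribute $O(1/M)$.

For the other terms, let $z'$ be obtained from $z$ by resampling $W_o$. If the indicators are evaluated at $z'$, these terms vanish, because $f_o(z)$ is independent of $z'$ and $f_v(z)=f_v(z')$. The total error of this replacement is at most $2\PP(R_F(z)\ne R_F(z'))$. By \eqref{eq:influence} it tends to zero as $|F|\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:lines}}
Put $\varepsilon_k=2^{-k}$. We inductively choose sets $F_k$ of strictly increasing size and lengths $M_k$. Lemma \ref{lem:segments} then gives families $\cS_k$, depending only on $R_k=R_{F_k}$, that cover $o$ with probability greater than $1-\varepsilon_k$. We also construct equivariant permutations $\tau_k$ of $V$, and put $\alpha_1=\mathrm{id}$ and $\alpha_{k+1}=\tau_k\alpha_k$. The essential point is that $\tau_k$ will depend only on $R_k$ and $R_{k+1}$.

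Suppose that $\cS_k$ and $\alpha_k$ are given. If $v$ is the first coset of $S\in\cS_k$, let $f^1_v=M_k$, and let $f^2_v$ be the number of empty cosets in $\alpha_k^{-1}S$. Otherwise let $f^1_v=f^2_v=0$. By mass transport, the means of $f^1_o$ and $f^2_o$ are within $\varepsilon_k$ of $1$ and $P_*$ respectively. Choose $M_{k+1}>M_k/\varepsilon_k$ and $F_{k+1}$ so that Lemma \ref{lem:lln} applies to both fields with error $\varepsilon_k$.

For $S'\in\cS_{k+1}$, list the segments of $\cS_k$ whose first coset lies in $S'$, in the order given by $S'$. Concatenate as many initial members of this list as fit in length $M_{k+1}$, and map the result, preserving order, onto an initial part of $S'$. This defines a partial injection $\tau_k^0$, which is a local function of $(R_k,R_{k+1})$. Extend it to a permutation $\tau_k$ by sending the last point of each finite path to its first point. This is possible by (M3).

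Let $X=\sum_{v\in S'}f^1_v$. The number of listed cosets that are dropped, plus the number of cosets of $S'$ left unfilled, is at most $|X-M_{k+1}|+2M_k$. By the choice of $M_{k+1}$ and (M2),
\begin{equation}\label{eq:kept}
\PP(\alpha_k(o)\notin\dom\tau_k^0)=\PP(o\notin\ran\tau_k^0)=O(\varepsilon_k).
\end{equation}
Call the ordered sets $\alpha_k^{-1}S$, $S\in\cS_k$, the \emph{$k$-cells}. By \eqref{eq:kept} and the Borel--Cantelli lemma, for every $v$ and all large $k$, the coset $v$ lies in a $k$-cell that is a subinterval of a $(k+1)$-cell. The increasing unions of these cells partition $V$ into infinite ordered sets. Let $T_z$ be the successor map. By (M3) it is a permutation with infinite orbits. Let $d_z(v)$ be the representative of $v$ in the first family $\cS_k$ that covers $v$.

\textbf{Proof of Item (1).} By \eqref{eq:influence} and the Borel--Cantelli lemma, we may assume that whenever $z\sim z'$ there is $k_0$ with $R_k(z)=R_k(z')$ for all $k\ge k_0$. Denote the objects built from $z'$ by primes. Then $\cS_k'=\cS_k$, $(\tau_k^0)'=\tau_k^0$ and $\tau_k'=\tau_k$ for $k\ge k_0$.

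For $k<k_0$, locality shows that $\cS_k$ and $\tau_k^0$ change at finitely many cosets. Only finitely many finite paths are affected, so $\tau_k$ also changes at finitely many cosets. This proves the statement about $d_z$, and shows that $\sigma=(\alpha_{k_0}')^{-1}\alpha_{k_0}$ is finitely supported. For every $k\ge k_0$ we have $(\alpha_k')^{-1}=\sigma\alpha_k^{-1}$. Thus $\sigma$ carries the ordered $k$-cells of $z$ onto those of $z'$, and so $T_{z'}=\sigma T_z\sigma^{-1}$.

\textbf{Proof of Item (2).} The number of empty cosets in $\alpha_{k+1}^{-1}S'$ differs from $\sum_{v\in S'}f^2_v$ by at most $|X-M_{k+1}|+2M_k$. By the choice of $M_{k+1}$ and (M2), the proportion of empty cosets in the $k$-cell of $o$ tends to $P_*$ in probability. By (M2), the sequence read along the orbit of $o$ is stationary. Birkhoff's theorem shows that its averages over intervals containing $o$, of lengths tending to infinity, converge to its frequency. Hence this frequency is $P_*$. \qed

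\section{Isomorphism over an arbitrary group}\label{sec:main}
\subsection{Some lemmas}
Let $\Gamma(p)=\Gamma(q)=\Gamma\ne\{1\}$ and $H(p)=H(q)<\infty$. For a finite group $K$, call $p$ and $q$ \emph{$K$-adjacent} if there are sets $P\subset A^K$ and $Q\subset B^K$, of equal positive weight, each with the following property: its $K$-translates are pairwise disjoint, and the ratios of the weights of the words outside all its translates generate $\Gamma$.

\begin{lemma}\label{lem:adjacent}
If $K\le G$ is finite and $p,q$ are $K$-adjacent, then $p\approx_Gq$.
\end{lemma}
\begin{proof}
Give the words of $kP$ and of $kQ$ the label $k$, and all other words the label $*$. Then $A^K$ and $B^K$ are compatible and satisfy (H1). For $x\in A^G$ write $x|_g=(x_{gk})_{k\in K}$ and $z(x)=\{g:x|_g\in P\}$. Define $z(y)$ for $y\in B^G$ using $Q$. Both sets have the law considered in Section \ref{sec:lines}. Moreover, $gk\in z(x)$ exactly when $x|_g$ has label $k$.

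Apply Theorem \ref{thm:lines} to $z=z(x)$, and attach to each coset $v$ the letter $x|_{d_z(v)}\in A^K$. Given $z$, these letters are independent, each conditioned on its label. By mass transport, the labels read along the $T_z$-orbit of $o$ form a stationary process. Let $\nu$ be its law. The translates of $P$ have equal conditional entropies. So by Theorem \ref{thm:lines}(2), the average conditional entropy along the orbit is $|K|H(p)$ minus the entropy of the label distribution. The same value is obtained for $q$. Thus (H2) holds.

Apply the map of Theorem \ref{thm:rel} along every orbit, and use the representatives $d_z$ to write the resulting letters of $B^K$ back into $G$. This defines $y\in B^G$, equivariantly. Labels are preserved, so $z(y)=z(x)$, and the construction can be inverted. For almost every $z$ it maps the conditional law of $x$ to that of $y$, orbit by orbit. Hence it preserves measure.

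Let $x\sim x'$ be in its domain. By Theorem \ref{thm:lines}(1), the permutation $\sigma$ matches the orbits of $x$ with those of $x'$, and matched orbits carry the same letters at all but finitely many cosets in total. So the output sequences are identical on all but finitely many orbits. On the others they are homoclinic, by Theorem \ref{thm:rel}. Since $\sigma$ and the change of representatives affect finitely many cosets, $y\sim y'$. The converse follows in the same way.
\end{proof}

\begin{lemma}\label{lem:intermediate}
Let $|K|=k\ge5$, $H(p)<\infty$ and $\Gamma=\Gamma(p)\ne\{1\}$. For every sufficiently small $\varepsilon>0$ there is an alphabet $(C,r)$ with $H(r)=H(p)$ and $\Gamma(r)=\Gamma$, which is $K$-adjacent to $p$ and has a subset $C_*$ of weight $\varepsilon$ whose weight ratios generate $\Gamma$.
\end{lemma}
\begin{proof}
Choose letters $a,b$ with $p(a)>p(b)$, and put $t=p(b)<1/2$ and $\gamma=t/p(a)$. Let $P$ consist of the word with $a$ at the identity and $b$ elsewhere. Its weight is $\pi=p(a)t^{k-1}$, and its translates are disjoint. They contain no word with $a$ at all but at most one site, and the ratios of such words generate $\Gamma$.

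Since $\pi\le(1-t)t^{k-1}$, there is $c_0\in(1-1/k,1)$ with $(1-c_0)c_0^{k-1}=\pi$. Then $m_0=1-c_0$ satisfies $m_0\le e\pi\le e\,p(a)t^4$. For small $\varepsilon$ we can solve
\[
c+m+\varepsilon=1,\qquad mc^{k-1}=\pi,
\]
with $c\to c_0$ as $\varepsilon\to0$. The alphabet $C$ will consist of one letter of weight $c$, a set $C_1$ of weight $m$, and a set $C_*$ of weight $\varepsilon$. All weights will lie in $c\Gamma$. Let $Q$ be the set of words with a letter of $C_1$ at the identity and the letter of weight $c$ elsewhere. It has weight $\pi$ and disjoint translates, which avoid $C_*^K$. It remains to arrange the entropy and the ratios in $C_*$.

Given $\mu>0$ and an integer $n\ge0$, split $\mu$ by repeatedly removing the largest element of $c\gamma^{\Z}$ that exceeds neither $\gamma^n\mu$ nor the remaining mass. If $R_i$ is the mass remaining before the $i$-th term $w_i$, then $\gamma^{n+1}R_i\le w_i\le\gamma^n\mu$. So $\sum w_i=\mu$. Since $\sum w_i\log(\mu/R_i)\le\int_0^\mu\log(\mu/s)\,ds=\mu$, the gain in entropy satisfies
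\begin{equation}\label{eq:split}
\mu n\log\tfrac1\gamma\le\sum_iw_i\log\frac\mu{w_i}\le\mu\bigl((n+1)\log\tfrac1\gamma+1\bigr).
\end{equation}

Form $C_1$ by splitting $m$ with $n=0$. Into $C_*$ put letters whose ratios generate $\Gamma$, together with an infinite sequence of \emph{spare} letters. Choose their weights in $c\Gamma$ so small that their total weight and their total contribution to the entropy are less than $\varepsilon/2$. Split the rest of the mass $\varepsilon$ with $n=0$. By \eqref{eq:split}, as $\varepsilon\to0$ the upper limit of the entropy of this alphabet is at most
\begin{align*}
m_0\bigl(\log\tfrac1{m_0}+\log\tfrac1\gamma+2\bigr)
&\le e\,p(a)t^4\bigl(1+5\log\tfrac1t\bigr)\\
&\le\frac e{16}\,t\bigl(1+5\log\tfrac1t\bigr)
<t\log\tfrac1t+\frac t2\le H(p).
\end{align*}
Here we used that the left side increases with $m_0$, that $p(a)t^3\le(1-t)t^3\le1/16$, and that $H(p)$ is at least the entropy of $(t,1-t)$.

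So for small $\varepsilon$ the entropy falls short of $H(p)$ by some $D>0$. Take a spare letter of weight $\mu$ with $\mu(2\log\frac1\gamma+1)<D/2$. Split it using the largest $n$ for which the right side of \eqref{eq:split} is less than $D$. The gain lies in $(D/2,D)$. Repeating this with a new spare letter each time gives, in the limit, an alphabet of entropy exactly $H(p)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
\textbf{First assertion.} If $\Gamma(p)=\{1\}$, both vectors are uniform on sets of the same size and there is nothing to prove. So let $\Gamma(p)\ne\{1\}$.

Suppose that $G$ has an element $g$ of infinite order. Apply Theorem \ref{thm:rel}, with $\cL=\{*\}$, on each left coset of $\langle g\rangle$. This is Stepin's construction \cite{St}, and it gives $p\approx_Gq$.

Otherwise $G$ has a finite subgroup $K$ with $|K|\ge5$. Indeed, either some element has order at least $5$, or $G$ is locally finite by Sanov's theorem \cite{Sa} that a group all of whose elements have order at most $4$ is locally finite. Apply Lemma \ref{lem:intermediate} to $p$ and to $q$ with the same $\varepsilon$, obtaining $(C,r)$ and $(C',r')$. The sets $C\setminus C_*$ and $C'\setminus C_*'$ show that $r$ and $r'$ are adjacent for the trivial subgroup. Lemma \ref{lem:adjacent} now gives
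\[
p\approx_Gr\approx_Gr'\approx_Gq.
\]

\textbf{Second assertion.} The algebra $\cM_p$ is the von Neumann algebra of the homoclinic relation on $(A^G,p^G)$ in the sense of Feldman and Moore \cite{FM}, with trivial $2$-cocycle. Under this identification the matrix units correspond to replacing one finite word by another, and the diagonal is $L^\infty(A^G)$. The product state is integration over the diagonal, and the Bernoulli action is induced by the shift. An isomorphism of measured equivalence relations induces an isomorphism of their algebras that preserves the diagonals. The isomorphism given by the first assertion is measure-preserving and $G$-equivariant, so the induced one preserves the states and conjugates the actions. \qed

\end{document}
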